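\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\T{{\mathbf T}}
\def\M{{\operatorname{M}}}
\def\A{{\mathcal A}}
\def\Q{{\mathcal Q}}
\def\m{{\mathfrak m}}
\def\eps{\varepsilon}

\begin{document}
\title{The trilinear maximal function below the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The trilinear maximal function with slopes $a_1,a_2,a_3$ maps $L^p\times L^p\times L^p$ to $L^{p/3}$ for some $p<3/2$ if and only if the cross ratio of $0,a_1,a_2,a_3$ is rational. In that case the critical exponent lies below $3/2$ by an amount comparable to the reciprocal of the logarithm of the height of the cross ratio. As an application, triple ergodic averages converge almost everywhere on $L^p$ for some $p<3/2$.
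\end{abstract}
\maketitle

\section{Introduction}

Fix distinct non-zero reals $a_1,a_2,a_3$, and consider the maximal function
$$T^*(f_1,f_2,f_3)(x):=\sup_{r>0}\frac1{2r}\int_{-r}^r\prod_{i=1}^3|f_i(x+a_it)|\,dt.$$
For integer slopes it has an ergodic counterpart, the supremum of the averages
\begin{equation}\label{erg}
\frac1N\sum_{n=1}^Nf_1(S^{a_1n}x)f_2(S^{a_2n}x)f_3(S^{a_3n}x),
\end{equation}
where $S$ is an invertible measure preserving transformation of a probability space. We study the exponents $1<p_i\le\infty$ for which
\begin{equation}\label{bound}
\|T^*(f_1,f_2,f_3)\|_q\lesssim\prod_{i=1}^3\|f_i\|_{p_i},\qquad \frac1q=\frac1{p_1}+\frac1{p_2}+\frac1{p_3}.
\end{equation}
This bound transfers to \eqref{erg}, by \cite[Appendix]{DTT}, and it then extends almost everywhere convergence from bounded functions to $f_i\in L^{p_i}$.

\subsection{Bounds inherited from two functions}
H\"older's inequality gives \eqref{bound} for $1/q<1$, and Lacey's bilinear theorem \cite{La} gives it for $1/q<3/2$. Demeter, Tao and Thiele \cite{DTT} extended Lacey's theorem to general multilinear averages, which they graded by a complexity $k$. The operator $T^*$ is the basic example with $k=2$. Their bounds for $k\ge2$ all come from $k\le1$, by placing some functions in $L^\infty$ and interpolating, and they single out this barrier as the obstacle to further progress.

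Such a reduction can never reach $1/q>2$, since the bilinear maximal function already fails on $L^1\times L^1$ \cite{AB,AG}. The recent bounds for the trilinear Hilbert transform \cite{O1,Hu} do not enter that region either.

\subsection{A single scale}
Beyond $1/q=2$ the problem becomes arithmetic. It depends on the cross ratio
$$\mathsf s:=\frac{a_1(a_3-a_2)}{a_2(a_3-a_1)}.$$
When $\mathsf s=a/b$ in lowest terms, its \emph{height} is $\mathsf h:=\max(|a|,|b|)$. Christ \cite{Ch} studied the average with $r=1$ fixed, using the sum--difference method of Bourgain \cite{Bo} and Katz and Tao \cite{KT}. He showed that it is bounded for some $p_1=p_2=p_3<3/2$ exactly when $\mathsf s$ is rational. Tao \cite{Ta} showed that the related sum--difference exponent improves on its trivial value by an amount comparable to $1/\log 2\mathsf h$. In the negative direction, Demeter \cite{De} showed that \eqref{bound} fails for the slopes $1,2,3$ when the $p_i$ are close to $1$.

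\subsection{Main results}
We show that the arithmetic gain survives the supremum over all scales, and we find its order of magnitude.

\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that the following holds for $1<p_1,p_2,p_3\le\infty$.
\begin{itemize}
\item[(i)] If $\mathsf s$ is rational, then \eqref{bound} holds when
\begin{equation}\label{range}
\frac1q<2+\frac c{\log2\mathsf h}\min_i\Big(1-\frac1{p_i}\Big),
\end{equation}
and fails when $1/q>2+C/\log 2\mathsf h$.
\item[(ii)] If $\mathsf s$ is irrational, then \eqref{bound} holds when $1/q<2$ and fails when $1/q>2$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let $a_1,a_2,a_3$ be distinct positive integers and assume \eqref{range}. Then the averages \eqref{erg} satisfy the maximal inequality corresponding to \eqref{bound}, and converge almost everywhere for all $f_i\in L^{p_i}$. In particular this holds for some $p_1=p_2=p_3<3/2$.
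\end{corollary}

\begin{proof}
The maximal inequality follows by transference. Convergence for bounded functions on arbitrary systems is in the preprint \cite[Section 2]{O2}, and extends by density.
\end{proof}

\begin{remark}
The main assertion is the positive part of (i) for $1/q>2$. The range $1/q<2$ comes from a bilinear estimate which we prove along the way, and the counterexamples are of the kind found in \cite{Ch,Ta}. Theorem \ref{main} does not use \cite{O1,O2}. Our constant $c$ is very small, and we do not determine the exact critical exponent for rational $\mathsf s$. As far as we know, it is unknown even at a single scale.
\end{remark}

The proof has three parts. First, for bounded functions, the supremum can be restricted to $\eps^{-O(1)}$ scales near each point, at the cost of an error $\eps$ (Theorem \ref{scales}, proved in Sections \ref{inc-sec}--\ref{four-sec}). This lets us lose logarithms afterwards. Second, a set which is not dense in any sumset contributes little (Proposition \ref{flat}, proved in Sections \ref{bil-sec} and \ref{flat-sec}). Third, what remains is governed by a few Bohr sets. These change at few scales, so the single scale estimate applies (Sections \ref{bohr-sec} and \ref{over-sec}).

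Several ideas are borrowed. Lemma \ref{glue} is a form of Walsh's dual function argument \cite{Wa}. Lemma \ref{two} was suggested by lower bounds for locally decodable codes \cite{KW} and by the entropy argument of Kaimanovich and Vershik \cite{KV}. Flatness is a variant of the spreadness used by Kelley, Lovett and Meka \cite{KLM}. The selection of intervals in Section \ref{bil-sec} follows the weighted maximal inequality of Fefferman and Stein \cite{FS}.

\section{Interpolation reductions}

Implied constants may depend on the $a_i$ and on fixed exponents such as $p_i,\kappa,T$. We write $\M$ for the Hardy--Littlewood maximal operator, put $\varphi_r:=\frac1{2r}1_{(-r,r)}$, and often identify a set with its indicator. A \emph{scale} is an integer power of $2$. After dilating each $f_i$, our averages become
$$A_r(x):=\int f_1(z_1)f_2(z_2)f_3(z_3)\varphi_r(t)\,dt,\qquad z_i:=b_ix+t,\quad b_i:=1/a_i.$$
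Put $c_i:=b_i-b_3$, so that $\mathsf s=c_2/c_1$. Each of $x,z_1,z_2,z_3$ is a linear combination, with non-zero coefficients, of any two of the others. Let $\gamma:=c/\log2\mathsf h$ if $\mathsf s$ is rational, and $\gamma:=0$ otherwise.

\begin{theorem}[First reduction]\label{first}
Let $f_i=1_{F_i}$ and $\delta_i:=\min(1,|F_i|)$. Suppose that $\sup_{r\le1}A_r>\lambda$ on a subset of $[0,1)$ of measure at least $1/10$. Then $\lambda\lesssim(\delta_i\delta_j)^{1-\kappa}$ for all $i\ne j$ and $\kappa>0$. If $\mathsf s$ is rational, then also $\lambda\lesssim(\max_i\delta_i)^{2+\gamma}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{first}]
The negative statements are proved in the Appendix. For the positive ones, choose $\max_i1/p_i<\vartheta<1$ with $1/q<2+\gamma(1-\vartheta)$. Write $\delta_i=e^{-u_i}$, with $u_1\ge u_2\ge u_3$, say. Comparing the coefficients of $u_3$, $u_1-u_3$ and $u_2-u_3$ gives, for small $\kappa$,
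$$\sum_iu_i/p_i\le(1-\kappa)\big(\vartheta(u_1+u_2)+(1-\vartheta)(2+\gamma)u_3\big).$$
So the conclusions of Theorem \ref{first} imply $\lambda\lesssim\prod|F_i|^{1/p_i}$.

Now suppose that $\sup_rA_r>\lambda$ on an arbitrary set $E$. By a limiting argument and a dilation we may assume that $E\subset[0,1/2)$ and $r\le1$. Following Stein \cite{St}, take $\lceil1/|E|\rceil$ independent uniform points $v\in[0,1/2)$, and replace $E$ and $F_i$ by the unions of the sets $E+v$ and $F_i+b_iv$. The first union has expected measure at least $1/10$. Hence $\lambda\lesssim\prod(|F_i|/|E|)^{1/p_i}$.

This is a restricted weak type estimate in an open range. Linearizing the supremum and applying multilinear Marcinkiewicz interpolation \cite{Ja} to the functions with $p_i<\infty$ gives \eqref{bound}.
\end{proof}

A \emph{selector} on $H\subset\R$ is a measurable function $r$ on $H$ whose values are finitely many scales. Inside an integral over $H$, the letter $r$ means $r(x)$. The \emph{cell} of $x$ is the dyadic interval of length $r(x)$ containing $x$, and $H_Q$ is the set of points with cell $Q$. The selector has \emph{depth} at most $N$ if
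$$\sum_{\text{cells }Q}\big(1+\operatorname{dist}(x,Q)/|Q|\big)^{-2}\le N\quad\text{for all }x\in H.$$
Every real number then lies in $O_C(N)$ of the dilated cells $CQ$, as one sees by taking $x$ in the shortest of those cells. If the cells have total length $O(N)$, then removing a set of measure $O(1/N)$ from $H$ makes the depth at most $N^2$.

\begin{theorem}[Few scales]\label{scales}
There is $c_0>0$ with the following property. Let $f_i:\R\to[-1,1]$, let $r\le1$ be a selector on $H\subset[0,1)$, and let $\theta\le1$ be a scale. Then there is a selector $r_\theta$ with $r\le r_\theta\le1$, whose cells have total length at most $2/\theta$, such that $\int_H|A_r-A_{r_\theta}|\,dx\lesssim\theta^{c_0}$.
\end{theorem}

\begin{definition}
A \emph{flag} is a family of measurable functions $w_r:\R\to[0,1]$, indexed by a finite range of scales and non-decreasing in $r$. It is \emph{$(\alpha,\eps)$-flat}, where $\alpha\le 1$, if
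\begin{equation}\label{flatdef}
\int w_r\,(1_A*1_B)\le\alpha|A||B|+\eps r^2
\end{equation}
for every $r$ and all sets $A,B$ of diameter at most $r$.
\end{definition}

Every flag is $(1,0)$-flat. With $O(\eps)$ in place of $\eps$, the bound \eqref{flatdef} extends from $1_A,1_B$ to $[0,1]$-valued functions whose supports have diameter $O(r)$.

\begin{proposition}[Bilinear estimate]\label{bil}
Let $i\ne j$, let $0<\tau\le1/100$, and let $n$ be an integer with $24\le n\le1/\tau$. Let $r\le\ell$ be a selector of depth $O(1/\tau)$ on a set $H$ of diameter $O(\ell)$. Let $f$ be a flag and $w$ an $(\alpha,\tau^{5n})$-flat flag. Then for $g\ge0$, uniformly in $n$ and $\tau$,
$$\int_H\!\int w_r(x)f_r(z_i)g(z_j)\varphi_r(t)\,dt\,dx\lesssim\frac{n^3\log^2(1/\tau)}{\tau^{24/n}}\,\alpha\int gf^\sharp+\tau\ell^{1/2}\|g\|_2.$$
Here, for a constant $C_0$ depending on the slopes,
$$f^\sharp(z):=\sup\{f_{r(x)}*\varphi_{C_0r(x)}(b_ix):x\in H,\ |z-b_jx|\le r(x)\}.$$
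\end{proposition}

When $w=1$ we take $n\sim\log(1/\tau)$, and the first factor is $O(\log^5(1/\tau))$.

\begin{theorem}[Second reduction]\label{second}
Let $\mathsf s$ be rational, fix $C_*$, and let $0<\delta<1$. Let $Q_0$ be a dyadic interval and $r\le|Q_0|$ a selector on $H\subset Q_0$. Assume that
\begin{equation}\label{stand}
r\text{ has depth at most }N:=\delta^{-C_*},\qquad \M1_{F_i}(b_ix)\le\delta\quad(x\in H,\ i=1,2,3).
\end{equation}
Let $\mu$ be a measure on $H\times\R$ with $d\mu\le\prod_i1_{F_i}(z_i)\varphi_r(t)\,dx\,dt$, whose $x$-marginal is at most $\delta^2dx$. Then its mass satisfies $\|\mu\|\lesssim\delta^{2+\gamma}|Q_0|$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{first} assuming the last three results]
Let $\delta$ be $\delta_i\delta_j$ or $C\max_i\delta_i$, according to the bound sought. We may assume that $\delta$ is small and $\lambda\ge\delta^3$. There is a selector on a set $H$ of measure $\gtrsim1$ on which $A_r>\lambda/2$ and $\M1_{F_i}(b_ix)\le C\delta_i$.

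Apply Theorem \ref{scales} with $\theta^{c_0}\sim\delta^4$, and discard a small part of $H$. This gives a selector of depth $\delta^{-O(1)}$ with $A_r>\lambda/4$. Proposition \ref{bil} with $w=1$ now gives $\lambda\lesssim\delta_i\delta_j\log^5(1/\delta)$ in the first case. In the second case Theorem \ref{second} gives $\min(\lambda,\delta^2)\lesssim\delta^{2+\gamma}$.
\end{proof}

\section{Bohr sets and a single scale}\label{bohr-sec}

For a finite set $\Gamma\subset\R$ we write $\Gamma t:=(\xi t)_{\xi\in\Gamma}\in\T^\Gamma$. The torus carries the $\ell^\infty$ metric $\|\cdot\|$.

\begin{lemma}[Windows]\label{win}
Let $|\Gamma|\le d$ and $0<\eps<1/2$. Any finite range of scales splits into $O(d\log(1/\eps))$ blocks of consecutive scales, called \emph{windows}, with the following property. Suppose that $r\le\ell$ lie in one window, and that $0\le\phi(z)\le\phi^+(z+v)$ whenever $\|\Gamma v\|\le\eps$. Then
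$$\phi*\varphi_r\lesssim\phi^+*\varphi_{3\ell},\qquad\phi*\varphi_\ell\lesssim\phi^+*\varphi_{2r}.$$
\end{lemma}

\begin{proof}
Let $U(r)$ be the open $\eps/2$-neighbourhood of $\{\Gamma t:|t|\le r/2\}$, so that $\eps^d\le|U(r)|\le1$. Group the scales by $\lfloor\log_2|U(r)|\rfloor$, and split off the two largest members of each group as singletons.

If $r\le\ell$ lie in one window, then each $|t|\le\ell$ equals $t'+v$ with $|t'|\le r$ and $\|\Gamma v\|\le\eps$. Otherwise $r<\ell$, and $U(r)$ and $U(r)+\Gamma t$ are disjoint subsets of $U(4\ell)$, which is impossible. Therefore
$$\phi*\varphi_r(z)\le2\phi^+*\varphi_{2r}(z+t),\qquad\phi*\varphi_r(z+t)\le2\phi^+*\varphi_{2r}(z).$$
Now average over $|t|\le\ell$.
\end{proof}

We use the following case of a theorem of Schoen and Sisask \cite[Theorem 5.4]{SS}. Let $A,B,F$ be subsets of a finite abelian group, where $A,B$ have density at least $\beta$ and $|B|\le|F|$. Let $\mu_A,\mu_B$ be the uniform probability measures on $A,B$. Then there is a Bohr set of rank $n\lesssim\eps^{-2}\log^4(2/\eps\beta)$ and radius $\gtrsim\eps\beta/n$ such that translation by any of its elements changes $\mu_A*\mu_B*1_F$ by at most $\eps$ in $L^\infty$.

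\begin{lemma}[Bohr pieces]\label{pieces}
Fix $T$, let $\rho$ be a fixed positive power of $\delta$, put $d:=\rho^{-3}$, and let $\delta$ be small. For any bounded set $F$ and any finite range of scales $r\le1$, there are a $(\rho,\delta^T)$-flat flag of sets $E_r$ and finitely many disjoint sets $P\subset F$, with scales $r_P\le1$, such that
\begin{equation}\label{split}
F=E_r\sqcup\bigsqcup_{r_P\ge r}P\quad\text{for every }r.
\end{equation}
Each $P$ has diameter at most $2r_P$. For each $P$ there are $\Gamma$ with $|\Gamma|\le d$ and an $e^d$-Lipschitz function $\Phi:\T^\Gamma\to[e^{-d},2]$ such that $\Phi(\Gamma z)\ge1$ on $P$, and $\int_I\Phi(\Gamma z)\,dz\lesssim|P|/\rho$ for every interval $I$ of length $r_P$.
\end{lemma}

\begin{proof}
Go through the scales in decreasing order. At each scale, remove pieces as follows until \eqref{flatdef} holds.

Suppose that the remaining set $F'$ violates \eqref{flatdef} for some $A,B$. Then $|A|,|B|\ge\delta^Tr$ and $\langle1_{F'},\mu_A*\mu_B\rangle>\rho$. Restrict $F'$ to an interval of length $2r$ containing $A+B$, and work in $\R/4r\Z$. Passing to the best subset of $B$ of measure $\rho|B|$, we may assume that $|B|<|F'|$.

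Discretize with a fine mesh, apply the theorem just quoted, and adjoin the reciprocal of the mesh as a frequency. This gives $\Gamma\subset\frac1{4r}\Z$ with $n:=|\Gamma|\lesssim\rho^{-2}\log^4(1/\delta)$, and $\eps\ge\delta^{O(1)}$, such that the inner product stays above $\rho/2$ when $F'$ is translated by any element of $V(\eps):=\{v:\|\Gamma v\|\le\eps\}$.

Since $|V(\eps)|\le4^n|V(\eps/2)|$, some $\eps'\in[\eps/2,\eps]$ has $|V(\eps'+\eps/4n)|\le2|V(\eps')|$. By averaging, $F'$ has density at least $\rho/2$ in a translate of $V(\eps')$. Let $P$ be the intersection. Then $|P|\ge\rho(\eps/2)^nr\ge e^{-d}r$. Take $\Phi$ to be $e^{-d}$ plus a cutoff between the corresponding cubes of radii $\eps'$ and $\eps'+\eps/4n$.
\end{proof}

The rationality of $\mathsf s$ is used only in the next lemma, which is a quantitative form of Christ's theorem.

\begin{lemma}[Single scale]\label{single}
Let $\mathsf s=a/b$ be rational. There is $\gamma_*=c_*/\log2\mathsf h\le1$, with $c_*>0$ absolute, such that if $|E_i|\le\delta\le1$ then
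$$\int\min\Big(\delta^2,\int\prod_i1_{E_i}(z_i)\,dt\Big)dx\lesssim\delta^{2+\gamma_*}.$$
\end{lemma}

\begin{proof}
There are constant multiples $u,v$ of $z_1,z_2$ such that $z_3=u+v$ and $x=-(u+\mathsf sv)/c_2$. Approximate the $E_i$ by finite unions of intervals and pass to Riemann sums. It then suffices to prove the following. Let $E_1,E_2,E_3\subset\Z$ have at most $n$ elements. Let $G\subset E_1\times E_2$ have $u+v\in E_3$ throughout, and let $bu+av$ take each value $O(\delta n)$ times on $G$. If $|G|\ge n^2/R$ with $R\ge2$, then $R^{O(\log2\mathsf h)}\gtrsim1/\delta$. All exponents $O(\cdot)$ here are absolute.

Discard the $u$ of degree less than $n/2R$. By the Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.29]{TV} and the Ruzsa triangle inequality, the remaining $u$ contain a set $A$ with $|A|\ge R^{-O(1)}n$ and $|A-A|\le R^{O(1)}n$. There is then a set $B\subset E_2$, each of whose elements has at least $R^{-O(1)}n$ neighbours in $A$, with $|G\cap(A\times B)|\ge R^{-O(1)}n^2$.

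For $v\in B$ the set $A+v$ contains at least $R^{-O(1)}n$ elements of $E_3$. Taking a maximal disjoint family of these sets gives $B\subset X+A-A$ with $|X|\le R^{O(1)}$. Bukh \cite{Bu} showed that $|A-A|\le K|A|$ implies $|\sum_i\lambda_i\cdot A|\le K^{O(\sum\log(1+|\lambda_i|))}|A|$ for non-zero integers $\lambda_i$. So $bu+av$ takes at most $R^{O(\log2\mathsf h)}n$ values on $A\times B$. Each is taken $O(\delta n)$ times on $G$, and the claim follows.
\end{proof}

\section{High-level overview of proof}\label{over-sec}

We now deduce Theorem \ref{second} from Proposition \ref{bil} and the following estimate.

\begin{proposition}[Flat sets]\label{flat}
For each $\kappa>0$ there is $T$ with the following property. Assume \eqref{stand}, with $|Q_0|=1$. If $E_r\subset F_1$ is a $(\rho,\delta^T)$-flat flag and $\rho\ge\delta$, then
$$\int_H\!\int1_{E_r}(z_1)1_{F_2}(z_2)1_{F_3}(z_3)\varphi_r(t)\,dt\,dx\lesssim\rho^{1/2}\delta^{2-\kappa}.$$
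The same holds with the indices permuted.
\end{proposition}

Different pieces in Lemma \ref{pieces} have different frequencies, and there may be very many pieces. We will pass to a single set of frequencies, one variable $z_j$ at a time.

\begin{definition}
A \emph{Bohr weight} at $j$ of complexity $K$ consists of a set $\Gamma$ with $|\Gamma|\le K$ and, for each dyadic interval $J$, an $e^K$-Lipschitz function $\Phi_J:\T^\Gamma\to[0,1]$. We put
$$R_r(z):=\Phi_J(\Gamma z)\quad(z\in J,\ |J|=r),\qquad R^*(z):=\sup_J1_{7J}(z)\Phi_J(\Gamma z),$$
and require that $\M R^*(b_jx)\le K\delta$ for $x\in H$.
\end{definition}

\begin{proposition}\label{ind}
Let $0\le k\le3$ and $\gamma_k:=1000^{k-3}\gamma_*/21$. In Theorem \ref{second}, suppose in addition that $d\mu\le\prod_{j\le k}R_{j,r}(z_j)\varphi_r(t)\,dx\,dt$, where $R_j$ is a Bohr weight at $j$ of complexity $\delta^{-\gamma_k}$. Then $\|\mu\|\lesssim\delta^{2+\gamma_k}|Q_0|$.
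\end{proposition}

The case $k=0$ is Theorem \ref{second}, and fixes the constant $c$ in Theorem \ref{main}.

\begin{proof}
We use downward induction on $k$. We may assume that $|Q_0|=1$ and $\delta$ is small.

\emph{The case $k=3$.} Let $K=\delta^{-\gamma_3}$. Apply Lemma \ref{win} to the union of the three frequency sets, with $\eps=\delta^3e^{-K}$. There are $O(K^2)$ windows. Let $r_0$ be the least scale in the window of $r=r(x)$. For $|t|<r$, each $z_j$ lies in one of three dyadic intervals $J_j$ of length $r$. Applying the lemma to each of the functions $t\mapsto\prod_j\Phi_{j,J_j}(\Gamma_jz_j)$ gives
$$\int\prod_jR_{j,r}(z_j)\varphi_r(t)\,dt\lesssim\int\prod_jR^*_j(z_j)\varphi_{2r_0}(t)\,dt+\delta^3.$$

Fix $r_0$ and a dyadic interval of length $r_0$ which meets $H$. On the corresponding range of $z_j$, the function $R_j^*$ has mean $O(K\delta)$. So the region where some $R_j^*(z_j)\le K^{-5}$ contributes $O(K^{-5}(K\delta)^2r_0)$. The sets $\{R^*_j>K^{-5}\}$ have density $O(K^6\delta)$. By Lemma \ref{single} and the bound on the $x$-marginal of $\mu$, they contribute $O((K^6\delta)^{2+\gamma_*}r_0)$. Summing,
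$$\|\mu\|\lesssim K^{-1}\delta^2+K^{20}\delta^{2+\gamma_*}+\delta^3\lesssim\delta^{2+\gamma_3}.$$

\emph{The inductive step.} Let $j=k+1$, and let $i,l$ be the other two indices. Write $z_i=\lambda z_j+\lambda'z_l$, and put
$$\rho:=\delta^{\gamma_j/300},\qquad d:=\rho^{-3},\qquad\sigma:=\delta^{\gamma_j/3},\qquad\eps:=e^{-2d},\qquad\tau:=e^{-3d^2}.$$
Only bounded portions of $F_1,F_2,F_3$ matter, so we may assume that these sets have measure $O(\delta)$. Apply Lemma \ref{pieces} to $F_i$. By Proposition \ref{flat}, the part of $\mu$ with $z_i\in E_r$ has mass $O(\rho^{1/2}\delta^{2-\kappa})$, which is acceptable.

For each piece $P$, with data $\Gamma,\Phi$, apply Lemma \ref{win} to $\Gamma\cup\lambda\Gamma$, to $\eps/d$, and to the scales $r\le r_P$. A \emph{block} consists of $P$, one of its $O(d^2)$ windows, with largest scale $\ell$, and a dyadic interval $I$ of length $\ell$. It contains the points $(x,t)$ with $z_i\in P$, $x\in I$, $|t|<r(x)$, and $r(x)$ in the window. We keep only non-empty blocks.

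Let $I_j,I_l,I_i$ be intervals of length $O(\ell)$ around $b_jI,b_lI,b_iI$, large enough for what follows, and let $\beta:=\ell^{-1}\int_{I_i}\Phi(\Gamma z)\,dz$. Then $\beta\gtrsim e^{-d}$, and
\begin{equation}\label{blocks}
\sum_{\text{blocks}}\beta\ell\lesssim d^2\sum_P|P|/\rho\lesssim d^3\delta.
\end{equation}

Fix a block. For $\omega\in\T^\Gamma$ let $A_\omega:=\{z:\|\lambda\Gamma z-\omega\|\le\eps\}$. Normalize Haar measure $d\omega$ so that $\int1_{A_\omega}d\omega=1$. Consider the dyadic subintervals $J$ of the $O(1)$ dyadic intervals of length $\ell$ near $b_jI$. Call $J$ \emph{$\omega$-rich} if $|F_j\cap A_\omega\cap J|>\sigma|A_\omega\cap7J|$. Let $\Omega_J$ be the set of $\omega$ for which $J$ is contained in an $\omega$-rich interval, and put
$$\Phi_J(\zeta):=\int_{\Omega_J}1_{\|\zeta-\omega\|\le\eps}\,d\omega,$$
with $\Phi_J:=0$ for all other $J$. These functions are $e^{3d}$-Lipschitz. With the frequencies $\lambda\Gamma$ they define functions $R_r$, non-increasing in $r$. Summing over the maximal $\omega$-rich intervals and integrating in $\omega$ gives
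\begin{equation}\label{rstar}
\int R^*\lesssim\delta\ell/\sigma.
\end{equation}
On the block we split $\mu$ into the parts $(1-R_r(z_j))\mu$ and $R_r(z_j)\mu$.

For the first part, write $1_{F_j}(1-R_r)=\int f^\omega_r\,d\omega$ near $b_jI$. Here, on an interval $J$ of length $r$, we set $f_r^\omega=1_{F_j\cap A_\omega}$ if $\omega\notin\Omega_J$ and $f_r^\omega=0$ otherwise. Then $f^\omega$ is a flag, and $\int_Jf_r^\omega\le\sigma|A_\omega\cap7J|$. By Lemma \ref{win},
$$(f^\omega)^\sharp\lesssim\sigma\ell^{-1}|A_\omega^+\cap I_j|,$$
where $A_\omega^+$ is defined with radius $\eps(1+1/d)$. Note that $\int1_{A^+_\omega}d\omega\lesssim1$, and that $\Phi(\Gamma z_i)\sim\Phi(\omega+\lambda'\Gamma z_l)$ for $z_j\in A_\omega^+$.

Apply Proposition \ref{bil} to $f^\omega$ and $g=1_{F_l\cap I_l}\Phi(\omega+\lambda'\Gamma\,\cdot)$, and integrate in $\omega$. The first part has mass
$$\lesssim d^{10}\sigma\ell^{-1}\int_{F_l\cap I_l}\int_{I_j}\Phi(\Gamma z_i)\,dz_j\,dz_l+\eps^{-d}\tau\ell\lesssim d^{10}\sigma\delta\beta\ell.$$
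By \eqref{blocks} these masses sum to $O(d^{13}\sigma\delta^2)$, which is acceptable.

Let $\mu'$ be the sum of the second parts. For each block, let $G$ be the density of the $z_j$-marginal of $R_r(z_j)\mu$, restricted to $r(x)\le\ell$ and $x\in CI$. We do \emph{not} require $z_i\in P$ here. By \eqref{rstar}, the set where $\M R^*(b_jx)>\delta^{1-\gamma_j}$ has measure $O(\delta^{\gamma_j}\ell/\sigma)$. Off this set the inductive hypothesis applies. Hence $\|G\|_1\lesssim\delta^{2+\gamma_j}\ell/\sigma$. Also $\|G\|_2\lesssim\ell^{1/2}$, by duality with $\M$.

Apply Cauchy--Schwarz in $z_j\in F_j$ to $\mu'$, and order the two resulting copies by scale. Since $R_r$ is non-increasing in $r$, the weight carried by the copy of larger scale can be moved to the other copy. Thus
$$\|\mu'\|^2\lesssim\delta\sum_{\text{blocks}}\int_{\text{block}}G(z_j)\,d\mu.$$
On a block, $(1_P)^\sharp\lesssim\beta$ by Lemma \ref{win}. So Proposition \ref{bil} bounds the integral by $O(d^{10}\beta\|G\|_1+\tau\ell)$. By \eqref{blocks},
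$$\|\mu'\|^2\lesssim d^{13}\delta^{4+\gamma_j}/\sigma\lesssim\delta^{4+2\gamma_k}.\qedhere$$
\end{proof}

It remains to prove Propositions \ref{bil} and \ref{flat}, and Theorem \ref{scales}.

\section{Proof of Proposition \ref{bil}}\label{bil-sec}

Where $f_r*\varphi_{C_0r}(b_ix)\le\tau^3$, H\"older's inequality bounds the inner integral by $O(\tau\M(g^{3/2})(b_jx)^{2/3})$, which is acceptable. Split the rest of $H$ into the sets where this average lies in $(\beta/2,\beta]$, with $\beta$ dyadic. On such a set, $g$ may be restricted to $\{f^\sharp>\beta/2\}$. So it suffices to prove the estimate with $f^\sharp$ replaced by an upper bound $\beta$ for the averages, and with $\tau^2$ in the last term.

Use the variables $y=z_i/b_i$ and $z=z_j/b_j$, so that $x=\lambda y+(1-\lambda)z$ with $\lambda\ne0,1$. Splitting $H$ among three shifted dyadic grids, we may enlarge the cells by a fixed factor so that they are nested and $x,y$ lie in the same cell $Q$. Write $w_Q,f_Q$ for the corresponding members of the flags, restricted to $Q$, and put $h_Q:=w_Q1_{H_Q}$. Then $\int f_Q\lesssim\beta|Q|$ if $C_0$ is large. Our form is $\lesssim\int gD$, where
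$$D(z):=\sum_Q\frac1{|Q|}\int h_Q(x)f_Q(y)\,dy.$$
With $\eps:=\tau^{5n}$ and $L:=\log(1/\eps)$, we will show that
\begin{equation}\label{moment}
\int D^n\lesssim nL^2\alpha\beta\int D^{n-1}+nL\eps(C/\tau)^n\ell.
\end{equation}
By H\"older's inequality this gives $\|D\|_n\le K\ell^{1/n}$ with $K\sim nL^2\alpha\beta+\tau^3$. The part of $D$ above $K\tau^{-24/n}$ then has $L^2$ norm at most $K\tau^{11}\ell^{1/2}\lesssim\tau^2\ell^{1/2}$, and the proposition follows.

Expand $D^n$ as a sum over cells $Q,Q_2,\dots,Q_n$, with variables $y,y_2,\dots,y_n$. At the cost of a factor $n$, assume that $Q$ is the shortest. Fix $Q_2,\dots,Q_n$. Then $Q$ ranges over the family $\Q$ of cells with $|Q|\le|Q_k|$ and $Q\subset CQ_k$ for all $k$. By the depth bound, errors of size $O(L\eps\sum_{Q\in\Q}|Q|)$ below add up to the last term of \eqref{moment}, and we omit them.

First fix the differences $m_k:=y_k-y=O(|Q_k|)$. Put $W(x):=\prod_kh_{Q_k}(x+\lambda m_k)$ and $F(y):=\prod_kf_{Q_k}(y+m_k)$. In the variables $x,y$ the remaining expression is
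$$\sum_{Q\in\Q}\int h_QW\cdot\frac1{|Q|}\int f_QF.$$
For dyadic $\sigma\in[\eps/2,1]$, let $\Q_\sigma(m)$ consist of the maximal $Q\in\Q$ with $\int f_QF>\sigma|Q|$. The $H_Q$ are disjoint and $w$ is a flag, so $\sum_{Q'\subset Q}h_{Q'}\le w_Q$. The expression is therefore at most
$$2\sum_\sigma\sum_{Q\in\Q_\sigma(m)}\int w_QW\cdot\frac1{|Q|}\int f_QF.$$

Now return to the variables $z,y,y_2,\dots,y_n$, and fix $\sigma$ and $y_2,\dots,y_n$ instead. Then $F$ is constant, and $W$ is a function $B(z)$. The sets
$$S_Q:=\{y\in Q:Q\in\Q_\sigma(y_2-y,\dots,y_n-y)\}$$
are disjoint. By flatness,
$$\sum_Q\frac1{|Q|}\iint w_Q(x)(f_Q1_{S_Q})(y)B(z)\,dy\,dz\le\alpha\sum_Q\int_{S_Q}f_Q\cdot\frac1{|Q|}\int_{CQ}B.$$
Group the cells according to the dyadic size $\sigma'\ge\eps$ of the last factor. By the maximal inequality, the cells of one group cover a set of measure $O(\|B\|_1/\sigma')$. Since $f$ is a flag, passing to the maximal cells of the group shows that $\sum\int_{S_Q}f_Q\lesssim\beta\|B\|_1/\sigma'$. So the right side is $O(L\alpha\beta\|B\|_1)$.

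Finally, integrating $B(z)$ against $\prod_kf_{Q_k}(y_k)\,dy_k/|Q_k|$ and summing over the $Q_k$ gives exactly $D(z)^{n-1}$. There are $O(L)$ values of $\sigma$, so \eqref{moment} follows. \qed

\section{Proof of Proposition \ref{flat}}\label{flat-sec}

Throughout this section $\delta$ is small and \eqref{stand} is in force. We first dominate an arbitrary set by flat sets times convolutions.

\begin{lemma}[Models]\label{model}
Fix $\kappa>0$, $T\ge1$ and a function $\mathsf f:[1,\infty)\to[1,\infty)$. Let $F$ have diameter $O(1)$. Then there is a finite family of sets $P$, each with a scale $r_P\le1$, a number $T\le T_P\lesssim1$, an $(\alpha_P,\delta^{\mathsf f(T_P)})$-flat flag of sets $(P_r)_{r\le r_P}$, and a function $\phi_P=\Theta_P^{-1}1_{A_P}*1_{B_P}$, where $A_P,B_P$ have diameter $O(r_P)$, such that
\begin{equation}\label{m1}
1_F\le\sum_{r_P\ge r}1_{P_r}\phi_P,\qquad\sum_P\delta^{T_P}r_P^2/\Theta_P\lesssim\delta^T.
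\end{equation}
The first bound holds for every $r$ in a given finite range of scales $r\le 1$. Moreover $\tilde F:=\sum_P\alpha_P\phi_P$ satisfies
\begin{equation}\label{m2}
\|\tilde F\|_1\lesssim\delta^{-2\kappa}|F|+\delta^T,\qquad\|\tilde F\|_2\le\delta^{-O(1)}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that a set $F'$ violates \eqref{flatdef} at scale $r$. By pigeonholing, there is $\eps r/8\le\Theta\le r$ such that $P:=F'\cap\{\Theta\le1_A*1_B<2\Theta\}$ satisfies
$$\Theta|P|\gtrsim(\alpha|A||B|+\eps r^2)/\log(1/\eps).$$
So $\phi:=\Theta^{-1}1_A*1_B$ is at least $1$ on $P$, and $\int\phi\lesssim\alpha^{-1}\log(1/\eps)|P|$ and $|P|\gtrsim\eps^2r$. Removing such pieces, from large scales to small, gives a decomposition \eqref{split} with an $(\alpha,\eps)$-flat remainder.

Generation $0$ consists of $P=F$, with $r_P=1$, $T_0=T$, $\Theta_P=1$, and long intervals $A_P,B_P$. Decompose each set $P$ of generation $n$ in the way just described, at the scales $r\le r_P$, with
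$$\alpha_P=\min(1,\delta^{T-n\kappa}),\qquad T_P=T_n,\qquad\eps=\delta^{\mathsf f(T_n)}.$$
The remainder is $P_r$. The removed pieces form generation $n+1$, and $T_{n+1}:=T+3\mathsf f(T_n)$. The process stops when $\alpha_P=1$, which happens after $O(1)$ generations.

The sets of one generation are disjoint. This gives \eqref{m1} and the first bound in \eqref{m2}. For the second, note that $\phi_P\lesssim\eps^{-1}$ is supported in an interval in which $P$ has density $\gtrsim\eps^2$, and use duality with $\M$.
\end{proof}

In the next lemma $x':=x+m$ and $z_i':=z_i+c_im$. These are the coordinates of a second point having the same value of $z_3$.

\begin{lemma}[Two flat factors]\label{twoflat}
For all $\kappa,T$ there is $T'$ with the following property. Let $E$ and $E'$ be $(\rho,\delta^{T'})$-flat and $(\alpha,\delta^{T'})$-flat flags of sets. Let $W,G$ be sets of diameter $O(\ell)$, where $\ell$ is a scale. Then
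\begin{multline*}
\int\!\!\int_{r(x)\le\ell}\int W(x')E_r(z_1)E'_r(z_1')F_2(z_2)G(z_2')\varphi_r(t)\,dt\,dx\,dm\\
\lesssim\delta^{1-4\kappa}\rho\alpha|W||G|+\delta^T\ell^2.
\end{multline*}
\end{lemma}

\begin{proof}
We may take $\ell=1$ and $\kappa<1/4$. Apply Lemma \ref{model} to $W$, with $T+C_*+1$ in place of $T$. Choose $\mathsf f$ so that Proposition \ref{bil} applies to the flag $P_r$ with $\tau=\delta^{T_P}$ and with first factor $O(\delta^{-\kappa})$. By \eqref{m1}, errors $O(\delta^{T_P-\kappa}r_P^2/\Theta_P)$ are acceptable.

Write $x'=\lambda z_1'+\lambda'z_2'$. Then
\begin{equation}\label{rect}
\phi_P(x')=\Theta_P^{-1}\int A_u(z_1')B_u(z_2')\,du,
\end{equation}
where $A_u:=(A_P+u)/\lambda$ and $B_u:=(B_P-u)/\lambda'$. The relevant $u$ lie in an interval of length $O(1)$. For each of them, $(x,m)$ lies in a square of side $O(r_P)$.

For fixed $P,u,m$, apply Proposition \ref{bil} with $w_r=P_r(\cdot+m)$ and
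$$f_r=E_r\cdot(E'_rA_u)(\cdot+c_1m),\qquad g=F_2\cdot(GB_u)(\cdot+c_2m).$$
The error term is acceptable. It remains to estimate
\begin{equation}\label{left}
\delta^{-\kappa}\sum_P\frac{\alpha_P}{\Theta_P}\iiint g(z)f^\sharp(z)\,dz\,dm\,du.
\end{equation}

Let $Q$ be a cell of length $r\le r_P$. We claim that for $x\in Q$,
\begin{equation}\label{excess}
f_r*\varphi_{C_0r}(b_1x)\lesssim\rho\alpha\,(A_u*\varphi_{Cr})(b_1x+c_1m)+e_Q(m,u),
\end{equation}
where $e_Q\ge0$ has mean $O(\delta^{T'})$ on each dyadic square of side $r$. On such a square, $z_1'$ is confined to a fixed interval $I$ of length $O(r)$. Put $V_u:=E_r'\cap A_u\cap I$. For fixed $u$, test the flatness of $E$ against $V_u$ and an arbitrary set of values of $m$. This shows that the positive part of
$$\int E_r(z)V_u(z+c_1m)\,dz-\rho|V_u|$$
has mean $O(\delta^{T'}r)$ in $m$. Similarly, only the portion $A'$ of $A_P$ in a fixed interval of length $O(r)$ contributes to $V_u$. The flatness of $E'$ shows that the positive part of $|V_u|-C\alpha|A'|$ has mean $O(\delta^{T'}r)$ in $u$. This proves \eqref{excess}.

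For a given $Q$, the relevant $(m,u)$ lie in a square of side $O(r_P)$, and $\sum_Q|Q|\lesssim N$. So the $e_Q$ contribute an acceptable error to \eqref{left} once $T'\ge C_*+\max T_P$.

For the main term, fix $u$ and $z':=z+c_2m$. If $|z-b_2x|\le r$, then $b_1x+c_1m=\Lambda(z)+O(r)$, where $\Lambda$ is affine with slope $b_1/b_2-c_1/c_2\ne0$. Consider the set of $z$ at which the supremum of the averages $A_u*\varphi_{Cr}$ in \eqref{excess} exceeds $\beta$. Each of its points is the centre of an interval $I$ with
$$|\Lambda^{-1}(A_u)\cap I|\gtrsim\beta|I|,\qquad|F_2\cap5I|\lesssim\delta|I|,$$
the second bound coming from \eqref{stand}. By the Vitali lemma, this set meets $F_2$ in measure $O(\delta|A_P|/\beta)$. Sum over dyadic $\beta\ge\tau$; smaller values give an acceptable error. The integral in $z$ is then $O(\delta^{1-\kappa}|A_P|)$.

Finally $\iint GB_u\,dz'\,du\lesssim|G||B_P|$. So the main term of \eqref{left} is $O(\delta^{1-2\kappa}\rho\alpha|G|\,\|\tilde W\|_1)$, and \eqref{m2} completes the proof.
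\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
We may assume that the $F_i$ have diameter $O(1)$ and measure $O(\delta)$. Apply Cauchy--Schwarz in $z_3$, and let $Q$ be the cell of the copy of larger scale. Let $G_Q$ be the part of $F_2$ within distance $|Q|$ of $b_2Q$. The square of our integral is $O(\delta\,\mathcal I)$, where
$$\mathcal I:=\sum_Q\frac1{|Q|}\int\!\!\int_{r(x)\le|Q|}\int H_Q(x')E_r(z_1)F_1(z_1')F_2(z_2)G_Q(z_2')\varphi_r(t)\,dt\,dx\,dm.$$

Apply Lemma \ref{model} to $F_1$, with exponent $C_*+4$, and with $\mathsf f$ the function $T\mapsto T'$ of Lemma \ref{twoflat}. We take the flatness exponent of $E$ larger than every $\mathsf f(T_P)$. As in \eqref{rect}, write $\phi_P(z_1')=\Theta_P^{-1}\int A_u(x')B_u(z_2')\,du$. Apply Lemma \ref{twoflat} with
$$E'_r=P_r,\qquad W=H_Q\cap A_u,\qquad G=G_Q\cap B_u,\qquad\ell=\min(|Q|,r_P).$$

Both the length of the range of $u$ and the distance from $P$ to $b_1Q$ are $O(\max(|Q|,r_P))$. So the errors add up to $O(N\sum_P\delta^{T_P}r_P^2/\Theta_P)=O(\delta^4)$. In the main terms, integrating in $u$ restores $\phi_P$. Hence
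$$\mathcal I\lesssim\delta^{1-4\kappa}\rho\int_H\!\int\tilde F_1(z_1)F_2(z_2)\varphi_{Cr}(t)\,dt\,dx+\delta^4.$$
By Proposition \ref{bil} and \eqref{m2}, the double integral is $O(\delta^{2-3\kappa})$. So $\mathcal I\lesssim\rho\delta^{3-7\kappa}$, and $\kappa$ was arbitrary.
\end{proof}

\section{Reduction to a single increment}\label{inc-sec}

The rest of the paper proves Theorem \ref{scales}. We first construct $r_\theta$.

For dyadic $Q\subset[0,1)$ let $a(Q):=\sum_{Q'\supseteq Q}|H_{Q'}|/|Q'|$. Mark $[0,1)$, and mark each $Q$ for which $\lfloor a(Q)/\theta\rfloor$ exceeds its value at the parent of $Q$. Let $r_\theta(x)$ be the length of the smallest marked interval containing the cell of $x$.

A point $y$ lies in at most $1+\theta^{-1}\sum_{Q\ni y}|H_Q|/|Q|$ marked intervals, so their total length is at most $2/\theta$. Along a chain of consecutive unmarked intervals, the numbers $|H_Q|/|Q|$ sum to less than $\theta$. Therefore
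\begin{equation}\label{round}
|\{x\in H\cap Q:r(x)\le|Q|<r_\theta(x)\}|\le\theta|Q|\quad\text{for every dyadic }Q.
\end{equation}
Also $r_{\theta/2}\le r_\theta$, and $r_\theta=r$ almost everywhere when $\theta$ is small.

Given two scales $r_-<r_+$, we write $\psi:=\varphi_{r_-}-\varphi_{r_+}$ and $\bar\psi:=\varphi_{r_-}+\varphi_{r_+}$.

\begin{lemma}[Pruning]\label{prune}
Let $s$ and $r_-<r_+$ be measurable functions on a space with a finite measure $\nu$, where $r_\pm$ take finitely many values. For $\Theta>0$ there is an open set $\Omega\subset\R$, with $|\Omega|\le6\|\nu\|/\Theta$, such that
$$\int_{(s-r_-,s+r_-)\not\subset\Omega}\bar\psi(z-s)\,d\nu\le\Theta\quad\text{for all }z.$$
\end{lemma}

\begin{proof}
Let $\Omega$ be the set where $3\int(\varphi_{3r_-}+\varphi_{3r_+})(z-s)\,d\nu>\Theta$. Among the retained intervals $(s-r_\pm,s+r_\pm)$ containing $z$, take a shortest one. It contains a point $z'\notin\Omega$, and all of these intervals satisfy $\varphi_{r_\pm}(z-s)\le3\varphi_{3r_\pm}(z'-s)$.
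\end{proof}

\begin{definition}
Let $1\le\Lambda\le1/\eta$. An \emph{increment} is a pair of selectors $r_-<r_+\le1$ on $H\subset[0,1)$, each of depth at most $\eta^{-2}$, such that for all dyadic $Q$, all $z$ and all $i$,
\begin{equation}\label{inc}
|\{x\in H\cap Q:r_-\le|Q|<r_+\}|\le\eta|Q|,\qquad\int_H\bar\psi_x(z-b_ix)\,dx\le\Lambda.
\end{equation}
A quantity is \emph{small} if it is $O(\Lambda^{C'}\eta^{c'})$ for some fixed $C',c'>0$.
\end{definition}

Restricting an increment to $\{x\in Q:r_+\le|Q|\}$ and rescaling $Q$ to $[0,1)$ gives another increment.

\begin{proposition}[Single increment]\label{gain}
For every increment and all $f_i:\R\to[-1,1]$, the integral $\int_H|A_{r_-}-A_{r_+}|\,dx$ is small.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{scales} assuming Proposition \ref{gain}]
Take $r_-=r_{\eta/2}$ and $r_+=r_\eta$ on the set where they differ. By \eqref{round} and Lemma \ref{prune}, they form an increment after a set of measure $O(\eta+1/\Lambda)$ is removed. Taking $\Lambda$ to be a small power of $1/\eta$ gives $\int_H|A_{r_{\eta/2}}-A_{r_\eta}|\lesssim\eta^{c_0}$. Sum over the scales $\eta\le\theta$.
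\end{proof}

\section{Blind queries}

We may assume that $\eta<1/2$. A \emph{system} is a finite measure $\nu$ on a standard Borel space, with scales $r_-(\xi)<r_+(\xi)\le1$ taking finitely many values. For a function $G$ with values in $[-1,1]$, put
$$\A(\nu,G):=\int\Big|\int G(\xi,t)\psi_\xi(t)\,dt\Big|\,d\nu(\xi).$$
A \emph{query} is a map $Z=(\pi,s)$ from the system to $\Pi\times\R$, with $s=O(1)$. The standard Borel space $\Pi$ carries a finite reference measure $\m$. We write $Z+t:=(\pi,s+t)$.

\begin{definition}
A query is \emph{blind} if
\begin{itemize}
\item[(B1)] the image of $\bar\psi(t)\,dt\,d\nu$ under $Z+t$ is at most $\m\otimes dz$;
\item[(B2)] for every scale $r$, the image of $1_{r_-\le r<r_+}\varphi_r(t)\,dt\,d\nu$ under $Z+t$ is at most $\eta\,\m\otimes dz$.
\end{itemize}
\end{definition}

Informally, the value of a blind query does not reveal the scale. For example, suppose that $r_\pm=r_\pm(x)$ come from an increment, and that
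\begin{equation}\label{attach}
\text{the image of $\nu$ under $(x,\pi,s-b_ix)$ is at most }1_H\,dx\otimes\varkappa
\end{equation}
for some measure $\varkappa$. By \eqref{inc}, $Z$ is then blind for $\nu/C\Lambda$, with $\m$ the $\pi$-marginal of $\varkappa$.

Let $Z$ be blind, and write $\nu=\int\nu_\pi\,d\m$. \emph{Gluing along $Z$} produces the system of pairs $(\xi,\xi^*)$, with scales $r_\pm(\xi)$ and measure
$$d\nu^\#:=\sum_{r^*\in\{r_\pm(\xi^*)\}}\varphi_{r^*}(s-s^*)\,1_{|s-s^*|+r_+<r^*}\,d\nu_\pi(\xi)\,d\nu_\pi(\xi^*)\,d\m(\pi).$$
The time variable of the starred copy is $t^*:=t+s-s^*$. Note that
\begin{equation}\label{dom}
d\nu^\#\le\bar\psi_{\xi^*}(t^*)\,d\nu_\pi(\xi)\,d\nu_\pi(\xi^*)\,d\m(\pi)\quad\text{whenever }|t|\le r_+.
\end{equation}

\begin{lemma}[Gluing]\label{glue}
Let $Z$ be blind, and put $G^\#:=G(\xi,t)G(\xi^*,t^*)$. Then
$$\A\big(\nu,F(Z+t)G\big)^2\lesssim\|F\|^2_{L^2(\m\otimes dz)}\big(\eta\log(1/\eta)\|\nu\|+\A(\nu^\#,G^\#)\big).$$
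\end{lemma}

\begin{proof}
Absorbing signs into $G$, the left side is $\langle F,D\rangle^2$, where $D=\sum_rD_r$ and
$$D_r(\pi,z):=\int G(\xi,z-s)\varphi_r(z-s)(1_{r_-=r}-1_{r_+=r})\,d\nu_\pi.$$
Write $\|D\|_2^2=\sum_{r^*}\langle D_{r^*},D_{r^*}+2\sum_{r<r^*}D_r\rangle$, and fix $\pi,\xi^*,r^*$. Only $\xi$ with $r_-\le r^*$ and $|s-s^*|<2r^*$ contribute, and each contributes $O(1/r^*)$. Those with $|s-s^*|+r_+<r^*$ give at most $2\A(\nu^\#,G^\#)$ in total.

Consider the others. If $r_+>\eta r^*$, then $r_-\le r<r_+$ for some scale $r\in[\eta r^*/2,r^*]$. By (B2), these $\xi$ have mass $O(\eta\log(1/\eta)r^*)$. If $r_+\le\eta r^*$, then $\xi$ contributes only when $s$ is within $\eta r^*$ of $s^*\pm r^*$. By (B1), these $\xi$ have mass $O(\eta r^*)$.
\end{proof}

\begin{lemma}[Two queries]\label{two}
For every $T$ there is $c_T>0$ with the following property. Let $Z_1,Z_2$ be blind, with probability measures $\m_1,\m_2$ as references. Suppose that the image of $\bar\psi(t)\,dt\,d\nu$ under $(Z_1+t,Z_2+t)$ is at most $\eta^{-T}(\m_1\otimes dz)\otimes(\m_2\otimes dz)$. Then for $|F_1|,|F_2|\le1$,
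$$\A\big(\nu,F_1(Z_1+t)F_2(Z_2+t)\big)\lesssim\eta^{c_T}.$$
\end{lemma}

\begin{proof}
This is trivial for $T<0$, so we may assume it for $T-1/2$. Glue along $Z_1$. By Lemma \ref{glue} it suffices to treat $\nu^\#$, with the queries $Z_2$ and $Z_2^*:=(\pi_2^*,s_2^*+s_1-s_1^*)$.

By \eqref{dom}, the two copies are dominated by conditionally independent ones given $Z_1+t$. So both queries are blind, with reference $\m_2$. For $Z_2$, integrate out $\xi^*$ using (B1) for $Z_1$. For $Z_2^*$, integrate out $\xi$ using (B1) or (B2) for $Z_1$.

Moreover, given $\xi$ and $t$, the density of $Z_2^*+t$ is at most $\eta^{-T}$. Regard the pair $(Z_2,Z_2^*)$ as a single query $Z$. Its position is $s_2$. Its parameter consists of $\pi_2,\pi_2^*$ and the difference of the two positions, and the reference is $\m_2\otimes\m_2$ times Lebesgue measure on a bounded interval. Then $Z$ is blind for $\eta^T\nu^\#$.

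For each value of the parameter apply Lemma \ref{prune} to $\nu^\#$, with $\Theta=\eta^{1/2-T}$. The resulting set $\Omega$ has total measure $O(\eta^{T-1/2})$. The retained part of $\nu^\#$ satisfies the hypothesis with $T-1/2$, and so is acceptable.

On the rest, $(s_2-r_-,s_2+r_-)$ lies in a component $I$ of a fibre of $\Omega$. Apply (B2) with a scale $r\in(|I|/2,|I|]$. This shows that the part with $r_+>|I|$ has mass $O(\eta^{1-T}|\Omega|)=O(\eta^{1/2})$.

Where $r_+\le|I|$, the integrand is a function of $Z+t$ which may be restricted to the union of the intervals $3I$. Apply Lemma \ref{glue} to this part of $\eta^T\nu^\#$, with $G=1$. Its last term vanishes because $\int\psi=0$. So the square of this contribution is
$$O\big(\eta^{-2T}|\Omega|\,\eta^{1+T}\log(1/\eta)\big)=O\big(\eta^{1/2}\log(1/\eta)\big).\qedhere$$
\end{proof}

The next lemma will produce blind queries. It says that the displacement of a glued copy, once blurred by an independent noise, carries little information about $x$. Let $\chi_r(t):=r^{-1}(1+|t|/r)^{-2}$ and $M_\ell k:=\sup_{r\ge\ell}k*\chi_r$. If $0\le k\le\eta^{-O(1)}$, the maximal inequality gives
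\begin{equation}\label{llog}
\int_{|v|\lesssim1}M_0k(v)\,dv\lesssim\log(1/\eta)\|k\|_1+\eta.
\end{equation}

\begin{lemma}\label{blur}
Let $r$ be a selector on $H\subset[0,1)$, let $k\ge0$, and fix $b\ne0$ and $C>0$. Put
$$p_\ell(x,v):=\int_{x+h\in H,\ r(x+h)\ge\ell}\varphi_{Cr(x+h)}(h)\,k(v-bh)\,dh.$$
Then for any measurable $\ell=\ell(x)\ge0$ and any $\theta>0$, the integral of $p_\ell$ over the set $\{(x,v):p_\ell>M_\ell k(v)/\theta\}$ is $O(\theta\|k\|_1)$.
\end{lemma}

\begin{proof}
It suffices to show that $\iint p_\ell^2/M_\ell k\lesssim\|k\|_1$. Expand the square, with $x_i=x+h_i$, and assume by symmetry that $r(x_1)\le r(x_2)=:r$. With $v_2:=v-bh_2$ we have $M_\ell k(v)\gtrsim k*\chi_r(v_2)$.

Change to the variables $h_1,x_1,x_2,v_2$, and bound $\varphi_{Cr}(h_2)$ by $O(\chi_r(x_2-x_1))$. The integral in $h_1$ is at most $1$. The integral in $x_1$ is
$$\int\chi_r(x_2-x_1)k(v_2+b(x_2-x_1))\,dx_1\lesssim k*\chi_r(v_2).$$
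What remains is $\int_H\int k(v_2)\,dv_2\,dx_2\le\|k\|_1$.
\end{proof}

\section{Proof of Proposition \ref{gain}}\label{four-sec}

We glue four times and then apply Lemma \ref{two}. Each time, \eqref{attach} shows that the query is blind for $\nu/C\Lambda$. By Lemma \ref{glue}, it is then enough to show that $\A$ is small for the glued system. We treat the two values of $r^*$ separately.

Below, $x$ always ranges over $H$. The functions $f_i,g_i,B,B'$ are arbitrary, with values in $[-1,1]$, and they absorb translations and rescalings. We use freely that $\A$ is monotone in the measure.

\subsection*{Step 1: gluing along $z_3$}
Call the new base point $y$. The integrand becomes
\begin{equation}\label{mod1}
f_1(z_1)f_2(z_2)\,g_1(z_3+c_1y)\,g_2(z_3+c_2y).
\end{equation}
Fix the cell $Q^*$ of $y$. Then $r_+(x)<|Q^*|$, and $x$ lies in one of $O(1)$ dyadic intervals of length $|Q^*|$. Replace $1_{H_{Q^*}}(y)$ by $1_{H_{Q^*}}+\eta^21_{Q^*}$. By the depth bound, these functions still have total integral $O(1)$.

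After rescaling, it suffices to treat \eqref{mod1} with $d\nu=w(y)\,dx\,dy$, where $w\le\eta^{-O(1)}$ is a probability density on $[0,1]$.

\subsection*{Step 2: gluing along $z_2$}
Put $a:=y^*-x^*$. The factor $f_2(z_2)$ is replaced by
$$f_1\big(z_2+(c_1-c_2)x^*\big)\,g_1\big(z_2+(c_1-c_2)x^*+c_1a\big)\,g_2\big(z_3+c_2(x+a)\big).$$
We now localize so that $a$ becomes uniformly distributed. Let $\theta\ge\eta$ be a scale, and let $\ell:=(r_+)_\theta$ be the selector of Section \ref{inc-sec}. By \eqref{round}, the part with $r^*<\ell(x)$ has mass $O(\theta)$, and we discard it.

Let $Q$ be the cell of $x$ for $\ell$, with centre $x_Q$. Given $x$, the density of $(a,x^*)$ is $O(\varkappa_Q)$, where
$$\varkappa_Q(a,x^*):=w(a+x^*)\,1_H(x^*)\,1_{r^*\ge|Q|}\,\varphi_{Cr^*}(x^*-x_Q).$$
The function $M_{|Q|}w$ is $\gtrsim1$ on bounded sets, and varies by a bounded factor on intervals of length $|Q|$. So Lemma \ref{blur}, with $v=x+a$, lets us discard those $(Q,a)$ for which
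$$\int\varkappa_Q(a,x^*)\,dx^*>\theta^{-1}M_{|Q|}w(x_Q+a),$$
again at a cost $O(\theta)$.

Replace $w(y)$ by $w(y)+1$. Restrict $a$ and $y$ to intervals of length $|Q|$, rescale, and normalize. By \eqref{llog} and $\sum|Q|\le2/\theta$, the normalizing factors sum to $O(\theta^{-2}\log(1/\eta))$.

We also have $\varkappa_Q\le\eta^{-O(1)}\sum|Q^*|^{-1}1_{Q^*}(x^*)$, summed over the $O(\eta^{-2})$ cells with $|Q^*|\ge|Q|$ and $x_Q\in CQ^*$. Let $j$ be the dyadic interval of length $|Q|$ containing $x^*$, and let $dj$ be the probability measure on such intervals induced by this sum. Let $m$ be $c_1-c_2$ times the rescaled position of $x^*$ in $j$. We arrive at the integrand
$$f_1(z_1)\,B(a,j,z_2+m)\,g_1(z_3+c_1y)\,g_2(z_3+c_2y)\,g_3(z_3+c_2(x+a))$$
and the measure $w(y)k(a,j,m)\,dx\,dy\,da\,dj\,dm$. Here $w$ is as in Step 1, all real variables are $O(1)$, and
\begin{equation}\label{k}
k\le\eta^{-O(1)},\qquad\iint k(a,j,m)\,dj\,dm\le1\quad\text{for every }a.
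\end{equation}
These bounds do not depend on $\theta$. So it suffices to prove smallness for such systems, and then take $\theta$ to be a small power of $\eta$.

\subsection*{Step 3: gluing along the last two factors}
Put $u:=x+a-y$. The product $g_2g_3$ is a function of $(u,z_3+c_2y)$. By \eqref{k}, the density of $(x,u,y)$ is at most $w(y)$. So \eqref{attach} holds, and we may glue along this query.

The copy has the same value of $u$, and $z_3^*=z_3+c_2(y-y^*)$. Put
$$d_1:=x^*-y,\quad d_2:=y^*-y,\quad d_3:=m^*-(c_1-c_2)y,\quad j':=(d_1,d_2,d_3,j^*).$$
Then $a^*=u-d_1+d_2$. Each of $z_1^*$, $z_2^*+m^*$ and $z_3^*+c_1y^*$ equals $z_3+c_1y$ plus a linear function of $(d_1,d_2,d_3)$. So the new integrand has the form
\begin{equation}\label{mod3}
f_1(z_1)\,B(a,j,z_2+m)\,B'(u,j',z_3+c_1y).
\end{equation}

Localize as in Step 1. Fix the cell $Q^*$ of $x^*$, and intervals of length $|Q^*|$ containing $y$, $y^*$ and $u$. This confines $x$ to $O(1)$ such intervals. Add $\eta^21_{Q^*}$ to $1_{H_{Q^*}}$, add $1$ to $w$, and rescale. The integer parts of $m,m^*$ are absorbed into $j,j^*$, with uniform reference measure. The normalizing factors sum to $O(1)$.

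We obtain probability densities $w,w_1,w_2\le\eta^{-O(1)}$ for $y,x^*,y^*$, and kernels $k,k^*$ obeying \eqref{k}. The measure becomes
\begin{equation}\label{nu3}
d\nu=k(a,j,m)\,k'(x+a-y,j',y)\,dx\,da\,dj\,dm\,dj'\,dy,
\end{equation}
where
$$k'(u,j',y):=w(y)w_1(y+d_1)w_2(y+d_2)\,k^*\big(u-d_1+d_2,j^*,d_3+(c_1-c_2)y\big).$$
We may normalize $dj'$ to be a probability measure. Then
\begin{equation}\label{kp}
k'\le\eta^{-O(1)},\qquad\int k'(u,j',y)\,dj'\le w(y)\quad\text{for every }u,y.
\end{equation}

\subsection*{Step 4: gluing along $z_1$}
The $x$-marginal of \eqref{nu3} is $O(1_H)$, so we may remove $f_1(z_1)$ from \eqref{mod3} by gluing. Stars now refer to this new copy. Put
$$h:=x^*-x,\qquad v:=m^*+(b_2-b_1)h,\qquad v':=y^*-h.$$
Then $z_2^*+m^*=z_2+v$ and $z_3^*+c_1y^*=z_3+c_1v'$. So the integrand is a function of $Z_1+t$ times a function of $Z_2+t$, where
\begin{align*}
Z_1&:=\big((a,j,a^*,j^*,v-m),\ b_2x+m\big),\\
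Z_2&:=\big((u,j',u^*,j'^*,v'-y),\ b_3x+c_1y\big).
\end{align*}
We check the hypotheses of Lemma \ref{two}.

\emph{Blindness.} Integrate out $y,j',y^*,j'^*$ using \eqref{kp}. The density of $(x,a,j,m,a^*,j^*,v)$ is then $O(k(a,j,m)p_0(x,v))$, where $p_0$ is formed from $k(a^*,j^*,\cdot)$ as in Lemma \ref{blur}. Let $\theta'\ge\eta$. After discarding mass $O(\theta')$, we may replace $p_0$ by $M_0k(a^*,j^*,\cdot)(v)/\theta'$, which does not depend on $x$.

Thus $Z_1$ satisfies \eqref{attach}. By \eqref{llog}, its reference measure has mass $O(\log(1/\eta)/\theta')$, and it has density $\eta^{-O(1)}$. The same argument applies to $Z_2$, using $u,u^*$ as variables in place of $a,a^*$, and \eqref{k} in place of \eqref{kp}.

\emph{Joint density.} Each of the two parameters determines
$$\zeta:=a^*-a=u^*-u+v'-y.$$
Given $\zeta$, the value $Z_1+t$ is described by $a,j,j^*$ and the two positions $z_2+m$, $z_2+v$. The value $Z_2+t$ is described by $u,j',j'^*$ and the two positions $z_3+c_1y$, $z_3+c_1v'$. By \eqref{dom}, the measure $\bar\psi(t)\,dt\,d\nu^\#$ has density at most
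$$\eta^{-O(1)}\,\bar\psi_x(z_1-b_1x)\,\bar\psi_{x^*}(z_1-b_1x^*)$$
in the variables $x,x^*,z_1,a,a^*,m,m^*,y,y^*$ and the four labels.

For fixed $x,x^*$, replace $m,m^*,y,y^*$ by the four positions. Then replace $z_1$ by $u$, using the relation $z_3+c_1y=z_1+c_1(a-u)$. This relation does not involve $x$ or $x^*$, so we may integrate these out by \eqref{inc}. Hence $\zeta$ and the coordinates listed above have joint density $\eta^{-O(1)}$.

Now disintegrate over $\zeta$. To each reference measure add the normalized product measure on its parameter space. Let $n(\zeta)$ be the sum of the two resulting masses, so that $1\le n(\zeta)\le\eta^{-O(1)}$. Divide the references by $n(\zeta)$ and enlarge them to probability measures. Lemma \ref{two} then applies to the conditional system divided by $C\Lambda n(\zeta)$, with a value of $T$ independent of $\theta'$. Integrating in $\zeta$ gives
$$\A\lesssim\theta'+\Lambda\eta^{c_T}\log(1/\eta)/\theta'.$$
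This is small when $\theta'$ is a small power of $\eta$. The proof of Proposition \ref{gain}, and with it the positive part of Theorem \ref{main}, is complete. \qed

\section{Appendix: counterexamples}

As in Lemma \ref{single}, choose coordinates in which the three functions are evaluated at $u$, $v$ and $u+v$, and $x$ is proportional to $u+\mathsf sv$.

Suppose that $\mathsf s=a/b$. Let $V$ be the set of integers with $k$ digits in base $5\mathsf h^2$, all less than $\mathsf h$. Then $|V|=\mathsf h^k$ and $|V+V|\le(2\mathsf h)^k$, and $bu+av$ is injective on $V\times V$. Take the indicators of $V+[0,1]$, $V+[0,1]$ and $V+V+[0,2]$. Then $T^*\gtrsim(5\mathsf h^2)^{-k}$ on a set of measure $\gtrsim\mathsf h^{2k}$. Letting $k\to\infty$ in \eqref{bound} gives $(\mathsf h/2)^{1/q}\le5\mathsf h^2$. For $\mathsf h>2$ this says
$$\frac1q\le2+\frac{\log20}{\log(\mathsf h/2)}.$$
For $\mathsf h\le2$ there is nothing to prove, since $1/q<3$.

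Suppose that $\mathsf s$ is irrational. Let $n$ be the denominator of a continued fraction convergent, and let $V:=\{0,\dots,n-1\}$. The $n^2$ points of $V+\mathsf sV$ are separated by $\gtrsim1/n$. Take the indicators of $V+[0,1/n]$, $V+[0,1/n]$ and $V+V+[0,2/n]$, each of measure $O(1)$. Then $T^*\gtrsim n^{-2}$ on a set of measure $\gtrsim n$. So \eqref{bound} forces $1/q\le2$.

\end{document}
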